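# Subexponential bounds for the tropical characteristic polynomial and for shadows of the Birkhoff polytope

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that computes all coefficients of the tropical characteristic polynomial of an $n\times n$ matrix with binary-encoded entries in time $2^{\tilde O(n^{2/3})}$ times a polynomial in the input length. It also solves minimum-weight exact bipartite matching. We prove that every planar projection of the Birkhoff polytope has at most $2^{\tilde O(\sqrt n)}$ vertices. This bounds the number of distinct tropical eigenvalues of a sparse matrix polynomial independently of its degree. The previous bounds for both problems were $2^{O(n)}$. Both results follow from a compression theorem: a perfect matching with no improving alternating cycle of size at most $L$ can be reconstructed from $\tilde O(n/L)$ of its edges.

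Throughout, $n\ge2$, $\log=\log_2$, implied constants are absolute, and $\tilde O$ hides powers of $\log n$.

## 1. Introduction

Let $A=A_0\oplus YA_1\oplus\dots\oplus Y^DA_D$ be an $n\times n$ matrix polynomial over the min-plus semifield. Its *tropical characteristic polynomial* is the min-plus permanent $P_A=\operatorname{per}A$. Its finite *tropical eigenvalues* are the breakpoints of the associated piecewise affine function. An ordinary matrix $A_0$ corresponds to $A=A_0\oplus YI$.

Akian, Bapat and Gaubert [1, Theorem 8.3] proved that the tropical eigenvalues are generically the valuations of the eigenvalues of a matrix polynomial over the Puiseux series. We study two basic questions about $P_A$.

### 1.1 Computing the coefficients

The tropical eigenvalues of a matrix, and hence the Newton polygon of $P_A$, can be computed in polynomial time [4, 8]. Whether the coefficients of $P_A$ can be computed in polynomial time is an open problem, stated in [1, Section 3] and again in [2]. It is also known as the *best principal submatrix* or *job rotation* problem. Polynomial algorithms exist for special classes of matrices [5].

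This is a weighted form of the exact matching problem of Papadimitriou and Yannakakis [16]. The method of Mulmuley, Vazirani and Vazirani [15] solves it in randomized time polynomial in the *magnitude* of the weights. Recent work concerns derandomization. Du [7] announces a deterministic polynomial algorithm for unweighted bipartite exact matching. Goel [9] derives deterministic time $2^{n^{o(1)}}$ for polynomially bounded weights from recent lower bounds for the permanent.

These results do not cover weights written in binary. For such weights the best general bound I know, even with randomization, is the $2^{O(n)}$ of dynamic programming over subsets.

**Theorem A.** *Let $G$ be a bipartite multigraph with $n$ vertices on each side, rational edge weights $w$, and edge labels $r_e\in\{0,\dots,D\}$, where $1\le D\le n$. There is a randomized algorithm with running time*
$$2^{O(D^{1/3}n^{2/3}\log^3n)}\cdot\operatorname{poly}(\text{input length})$$
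*that does the following with probability at least $2/3$. For every $k$, it finds a minimum-weight perfect matching with label sum $k$, or correctly reports that none exists.*

*In particular, all coefficients of the tropical characteristic polynomial of an $n\times n$ matrix can be computed in randomized time $2^{O(n^{2/3}\log^3n)}\cdot\operatorname{poly}(\text{input length})$.*

For the last sentence, represent each finite entry $(A_j)_{ab}$ by an edge $ab$ with that weight and with label $j$. The coefficient of $Y^k$ in $P_A$ is the least weight of a perfect matching with label sum $k$.

### 1.2 Counting the eigenvalues

Suppose each entry of $A$ is a single monomial, of arbitrary degree. The tropical eigenvalues are then the breakpoints of a parametric assignment problem. They correspond to edges of a planar projection, or *shadow*, of the Birkhoff polytope.

Hrubeš and Yehudayoff [10] showed that the maximum number of vertices of such a shadow lies between $2^{\Omega(\log^2n)}$ and $2^{O(n)}$, and asked for its true order. The lower bound comes from Carstensen's construction for parametric shortest paths [6]. I know of no earlier unconditional subexponential upper bound. One would follow from the $\tau$-conjecture for Newton polygons [11].

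**Theorem B.** *Let $G$ be a simple bipartite graph with $n$ vertices on each side. Every linear image in $\mathbb R^d$ of its perfect matching polytope has at most*
$$2^{O(\sqrt{dn}\,\log^{5/2}n)}$$
*vertices. In particular, every shadow of the Birkhoff polytope has at most $2^{O(\sqrt n\log^{5/2}n)}$ vertices.*

**Corollary.** *A regular $n\times n$ min-plus matrix polynomial with $t$ terms has at most $t\cdot2^{O(\sqrt n\log^{5/2}n)}$ distinct finite tropical eigenvalues, whatever its degree.*

Here *regular* means that $P_A$ is not identically $+\infty$. By [1, Theorem 8.3], the same bound holds for the number of distinct valuations of the nonzero finite eigenvalues of a $t$-term matrix polynomial over the Puiseux series with generic leading coefficients.

### 1.3 The compression theorem

A cycle with $2j$ edges has *size* $j$. Two parallel edges form a cycle of size 1. A weight vector $w$ is *generic* if its alternating sum around every cycle is nonzero. For a perfect matching $M$ and an $M$-alternating cycle $C$, put
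$$w\langle C\rangle=w(C\setminus M)-w(C\cap M).$$
We call $M$ *$L$-optimal* if $w\langle C\rangle\ge0$ for all $M$-alternating cycles of size at most $L$.

**Theorem C.** *There are a constant $c$ and a procedure $\mathrm{Dec}$ with the following property. Let $G$ be a bipartite multigraph with $m$ edges and at most $n$ vertices on each side. Let $w$ be generic, let $1\le L\le n$, and put*
$$\tau=\lceil cn\log^3n/L\rceil .$$
*For each $L$-optimal perfect matching $M$, with probability at least $1/2$ over a random seed $\xi$, there is a set $T\subseteq M$ with*
$$|T|\le\tau\qquad\text{and}\qquad\mathrm{Dec}(G,w,n,L,T;\xi)=M.$$
*For rational $w$, the procedure runs in polynomial time.*

*Consequently, there are at most $2(m+1)^\tau$ perfect matchings that are $L$-optimal.*

The exponent is optimal up to logarithmic factors. In a disjoint union of cycles of size $L+1$, all $2^{n/(L+1)}$ perfect matchings are $L$-optimal.

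The proof has three steps.

1. An $L$-optimal matching weighs no more than any fractional perfect matching with expansion at least about $(\log n)/L$ (Section 2).
2. By duality, there is one random cut that every $L$-optimal matching crosses rarely (Section 3).
3. We cut recursively and record the crossing edges (Section 4).

The first step uses an exact decomposition into short cycles, with no error term. This is why the magnitudes of the weights play no role.

The region-growing argument and the metric relaxation of expansion are due to Leighton and Rao [12]. Counting solutions through a short encoding is in the spirit of Paturi, Pudlák and Zane [17]. Besides standard linear programming and the integrality of the bipartite matching polytope, we use one external theorem. For $S\subseteq X$, let $d_S(u,v)=1$ if $S$ contains exactly one of $u,v$, and $d_S(u,v)=0$ otherwise.

**Embedding theorem** (Bourgain [3]; algorithmic form by Linial, London and Rabinovich [13]). *There is a constant $c_0$ such that every pseudometric $d$ on a set $X$ of $s\ge2$ points admits subsets $S_i\subseteq X$ and numbers $\alpha_i>0$ with*
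$$\frac{d}{c_0\log s}\le\sum_i\alpha_id_{S_i}\le d .$$
*For rational $d$, polynomially many such sets, with rational coefficients, can be computed in deterministic polynomial time.*

This is the embedding into $\ell_1$ with distortion $O(\log s)$, with each coordinate split into threshold cuts.

## 2. Expanding circulations split into short cycles

Consider a digraph on a set $V$ of $N\ge2$ vertices, with loops and parallel arcs allowed. Let its arcs have weights $P_e>0$, such that every vertex has total in-weight 1 and total out-weight 1. Write $\delta^+S$ for the set of arcs leaving $S$. Assume that, for some $0<\phi\le1$,
$$P(\delta^+S)\ge\phi\min(|S|,N-|S|)\qquad\text{for all }S\subseteq V.\tag{1}$$
The digraph is then strongly connected, and its reverse also satisfies (1). Put
$$\Lambda=\phi^{-1}\ln(4N/\phi)>1,\qquad\kappa=\lceil42\Lambda\rceil\le43\Lambda .$$
For a walk $W$, let $\mathbf 1_W$ be the vector counting how often $W$ uses each arc.

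The first lemma is a directed form of the short-path routing theorem of [12]. We need a bound on the length of every walk, so we give a full proof.

**Lemma 1.** *For each ordered pair $(u,v)\in V^2$ there is a probability distribution on walks $W_{uv}$ from $u$ to $v$ with at most $\kappa$ arcs, such that*
$$F:=\frac1N\sum_{u,v}\mathbb E\,\mathbf 1_{W_{uv}}\le\kappa P .$$

*Proof.* The achievable vectors $F$ form a polytope. By the separation theorem it suffices to prove the following. For every $y\ge0$ with $\sum_eP_ey_e=N$, there are walks $W_{uv}$ with at most $\kappa$ arcs whose $y$-length, averaged over the $N^2$ pairs, is at most $\kappa$.

Give arc $e$ the length $\ell_e=1+y_e$. Let $\operatorname{vol}(S)$ be the sum of $P_e\ell_e$ over the arcs with tail in $S$. Then $\operatorname{vol}(V)=2N$. Put
$$\eta=\phi/16,\qquad R=\eta^{-1}\ln(2N+1)\le16\Lambda .$$

*Step 1: a central vertex.* Start with $Z=\emptyset$. Repeat the following as long as $|Z|<N/4$ and some $o\notin Z$ reaches at most $N/2$ vertices within $\ell$-distance $R$ in the digraph induced on $V\setminus Z$.

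Let $S_t$ be the out-ball of radius $t$ around $o$ in that digraph. Let $h(t)$ be the $P$-weight of the arcs from $S_t$ to $V\setminus(Z\cup S_t)$, and let $g(t)=1+\int_0^th$. An arc $e$ contributes to $h$ on an interval of length at most $\ell_e$, so
$$g(t)\le1+\operatorname{vol}(S_t)\le2N+1 .$$
If $h>\eta g$ throughout $[0,R]$, then $g(R)>e^{\eta R}=2N+1$, which is impossible. Hence some $t\le R$ satisfies $h(t)\le\eta(1+\operatorname{vol}(S_t))$. Add this $S_t$ to $Z$.

The added sets are nonempty and disjoint. Every arc leaving the final set $Z$ was counted when its tail was added. Therefore
$$P(\delta^+Z)\le\eta(N+2N)<\phi N/4 .$$
Also $|Z|<3N/4$, because each added set has at most $N/2$ vertices. By (1), we must have $|Z|<N/4$. So the process stopped because every vertex outside $Z$ reaches more than $N/2$ vertices within distance $R$.

Apply the same argument to the reverse digraph, and choose $o$ outside both exceptional sets. We obtain sets $Y^-$ and $Y^+$, each with more than $N/2$ vertices. Every vertex of $Y^-$ reaches $o$ within distance $R$, and $o$ reaches every vertex of $Y^+$ within distance $R$. These paths have at most $R$ arcs and $y$-length at most $R$.

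*Step 2: reaching $Y^-$.* Put $\varepsilon=\phi/2$. Give a walk $e_1\dots e_j$ the value $\sum_i(1+\varepsilon)^{i-1}\ell_{e_i}$. Let $f(u)$ be the least value of a walk from $u$ to $Y^-$. Then $f=0$ on $Y^-$, and every arc $e=(u,v)$ satisfies
$$f(u)\le\ell_e+(1+\varepsilon)f(v).$$
For $t\ge0$, the set $\{f>t\}$ has fewer than $N/2$ vertices. Integrating (1) over these sets gives
$$\phi\sum_uf(u)\le\sum_{e=(u,v)}P_e\,(f(u)-f(v))_+\le2N+\varepsilon\sum_vf(v).$$
Thus $\sum_uf(u)\le4N/\phi$. In particular, the minimizing walks have average $y$-length at most $4/\phi$. If one of them has $j\ge1$ arcs, then $(1+\varepsilon)^{j-1}\le4N/\phi$, so $j\le1+4\Lambda\le5\Lambda$.

The reverse digraph gives walks from $Y^+$ to every vertex, with the same bounds.

*Step 3: concatenation.* Let $W_{uv}$ go from $u$ to $Y^-$, then to $o$, then to $Y^+$, and then to $v$. It has at most $2R+10\Lambda\le\kappa$ arcs. The average $y$-length is at most $2R+8/\phi\le\kappa$. ∎

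**Lemma 2.** *The vector $P$ is a nonnegative combination of incidence vectors of directed cycles with at most $4\kappa$ arcs.*

*Proof.* Take $F$ from Lemma 1. It is a circulation, since equally many of the walks start and end at each vertex. Hence $P'=P-F/\kappa$ is a nonnegative circulation with out-weight at most 1 at each vertex.

Consider the Markov chain that, at a vertex $u$, takes each outgoing arc $e$ with probability $P'_e$, and otherwise stays at $u$ without using an arc. Since $P'$ is a circulation, the uniform distribution is stationary.

Start at a uniform vertex $u$ and run the chain for $2\kappa$ steps, arriving at $v$. Choose an independent uniform vertex $z$, and append $W_{vz}$ and $W_{zu}$. The result is a closed walk $W$ with at most $4\kappa$ arcs. Each of the pairs $(v,z)$ and $(z,u)$ is uniform on $V^2$. Therefore
$$\mathbb E\,\mathbf 1_W=\frac{2\kappa P'+2F}{N}=\frac{2\kappa}{N}P .$$
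Finally, every closed walk splits into directed cycles no longer than itself. ∎

We now fix $G,w,n,L$ as in Theorem C and set
$$\phi=700\lceil\ln n\rceil/L .\tag{2}$$
If $\phi>1$, then $\tau\ge n$ for a large enough constant $c$, and the procedure that returns $T$ proves Theorem C. Assume from now on that $\phi\le1$. Since $1/\phi\le n$, every $N$ with $2\le N\le n$ satisfies
$$4\kappa\le172\,\phi^{-1}\ln(4n^2)\le688\,\phi^{-1}\ln n\le L.\tag{3}$$

Let $X$ be a set of vertices of $G$. For $S\subseteq X$, write $\delta S$ for the set of edges between $S$ and $X\setminus S$. A *fractional perfect matching* of $G[X]$ is a nonnegative edge vector with sum 1 at every vertex of $X$.

**Lemma 3.** *Let $|X|\ge4$, and let $p$ be a fractional perfect matching of $G[X]$ with*
$$p(\delta S)\ge\phi\min(|S|,|X\setminus S|)\qquad\text{for all }S\subseteq X.\tag{4}$$
*Then $w(M)\le w\cdot p$ for every $L$-optimal perfect matching $M$ of $G[X]$.*

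*Proof.* Let $M(x)$ denote the edge of $M$ at the vertex $x$. Form a digraph whose vertices are the $N=|X|/2$ edges of $M$. For every edge $e=ab$ with $p_e>0$, where $a$ is on the left side, add an arc from $M(a)$ to $M(b)$. Give it weight $P_e=p_e$ and cost $\gamma_e=w_e-w_{M(a)}$.

All in-weights and out-weights equal 1. A set $S$ of edges of $M$ covers a set $\hat S$ of $2|S|$ vertices, and $p(\delta\hat S)=2P(\delta^+S)$. So (4) implies (1).

A directed cycle with $j$ arcs is of one of two kinds. It may be a loop coming from an edge of $M$, which has cost 0. Otherwise it corresponds to an $M$-alternating cycle $C$ of size $j$, and has cost $w\langle C\rangle$. Hence every directed cycle with at most $L$ arcs has nonnegative cost. By Lemma 2 and (3),
$$0\le\sum_eP_e\gamma_e=w\cdot p-w(M).\qquad∎$$

## 3. One random cut for all local optima

For $S\subseteq X$, put
$$q_X(S)=\frac{|S|\,|X\setminus S|}{|X|}\ \ge\ \tfrac12\min(|S|,|X\setminus S|).$$

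**Lemma 4.** *Suppose $|X|\ge4$ and $G[X]$ has a perfect matching. There is a distribution $\nu_X$ on the nonempty proper subsets of $X$ such that every $L$-optimal perfect matching $M$ of $G[X]$ satisfies*
$$\mathbb E_{S\sim\nu_X}|M\cap\delta S|\le\beta\;\mathbb E_{S\sim\nu_X}\,q_X(S),\qquad\text{where }\beta=8c_0\phi\log(2n).\tag{5}$$
*For rational $w$, the distribution can be computed and sampled in polynomial time.*

*Proof.* Let $\mathcal P$ be the polytope of fractional perfect matchings of $G[X]$. Let $\mathcal D$ be the polytope of pseudometrics $d$ on $X$ with $\sum_{\{u,v\}}d(u,v)=|X|$. Define
$$p(d)=\sum_{e=uv}p_e\,d(u,v),\qquad g(p)=\min_{d\in\mathcal D}p(d).$$
The function $g$ is continuous. For each nonempty proper subset $S$ we have $d_S/q_X(S)\in\mathcal D$. Thus $g(p)\ge2\phi$ implies (4). Put
$$\theta=\min\{w\cdot p:\ p\in\mathcal P,\ g(p)\ge2\phi\},\qquad Q=\{p\in\mathcal P:\ w\cdot p\le\theta\},$$
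where the minimum of the empty set is $+\infty$. By Lemma 3, $Q$ contains every $L$-optimal perfect matching of $G[X]$.

We claim that $g\le2\phi$ on $Q$. This is clear if $\theta=+\infty$, so suppose $\theta$ is finite. By genericity and the integrality of $\mathcal P$, the weight has a unique minimizer $M_0$ on $\mathcal P$, and it is a perfect matching. Since $|X|\ge4$, the two ends of one of its edges form a proper subset of $X$ that no edge of $M_0$ crosses. So $g(M_0)=0$, and uniqueness gives $w(M_0)<\theta$.

Suppose some $p\in Q$ had $g(p)>2\phi$. Moving $p$ slightly towards $M_0$ would keep $g\ge2\phi$ and bring the weight below $\theta$. This contradicts the definition of $\theta$ and proves the claim.

By the minimax theorem, there is a single $d\in\mathcal D$ with $p(d)\le2\phi$ for all $p\in Q$. Apply the embedding theorem to $d$, and discard any $S_i$ equal to $\emptyset$ or $X$. For every $L$-optimal $M$ we get
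$$\sum_i\alpha_i|M\cap\delta S_i|\le2\phi,\qquad\sum_i\alpha_i\,q_X(S_i)\ge\frac1{c_0\log|X|}.$$
Choosing $S_i$ with probability proportional to $\alpha_i$ gives (5) with $\beta/4$ in place of $\beta$.

Now suppose $w$ is rational. The polytope $\mathcal D$ has polynomially many constraints. Dualizing the minimum that defines $g$ expresses $\theta$ as the value of a linear program of polynomial size. Dualizing the inner maximum in $\min_{d\in\mathcal D}\max_{p\in Q}p(d)$ gives a second such program, which produces $d$.

Finally, replace the sampling probabilities by dyadic probabilities of polynomial bit length, each within a factor 2 of the original. This loses a factor of at most 4, and sampling then takes polynomially many fair coins. ∎

## 4. Proof of Theorem C

The procedure $\mathrm{Dec}$ keeps a list of disjoint vertex sets, called *pieces*. Initially the only piece is the whole vertex set. While the list is nonempty, it removes the first piece $X$ and proceeds as follows.

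1. If $X$ is empty, it discards $X$. If $G[X]$ has no perfect matching, it stops with failure.
2. If $|X|=2$, it outputs the cheapest edge of $G[X]$.
3. Otherwise it samples $S\sim\nu_X$, using a fresh block of the seed. It outputs the edges of $T\cap\delta S$ and deletes their ends. It appends what remains of $S$ and of $X\setminus S$ to the list.

Step 3 splits a piece into two nonempty sets before deleting vertices, so it is executed fewer than $2n$ times. Each $\nu_X$ is computed from $G[X]$, $w$ and $\phi$ alone. The running time is therefore polynomial for rational $w$.

Fix an $L$-optimal perfect matching $M$, and first run the procedure with $T=M$. By induction, $M$ restricts to a perfect matching of every piece, and this restriction is $L$-optimal. In step 2, the edge of $M$ is the unique cheapest edge, by 1-optimality and genericity. So the procedure outputs $M$.

Let $T^*\subseteq M$ be the set of edges output in step 3 during this run. With the same seed, the run with $T=T^*$ is identical, because $T^*\cap\delta S=M\cap\delta S$ at every step. It remains to bound $|T^*|$.

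Let $(X_i,S_i)$ be the piece and the cut in the $i$th execution of step 3. Applying (5) conditionally on the past and summing gives
$$\mathbb E|T^*|\le\beta\,\mathbb E\sum_iq_{X_i}(S_i).\tag{6}$$

Consider the potential $\sum_X|X|\ln|X|$, summed over the current pieces, with $0\ln0=0$. It starts at no more than $2n\ln(2n)$ and stays nonnegative. Deleting vertices or pieces does not increase it. Splitting a piece of size $s$ into parts of sizes $s_1$ and $s_2$ lowers it by
$$s_1\ln\frac s{s_1}+s_2\ln\frac s{s_2}\ \ge\ \frac{2s_1s_2}{s},$$
since $\ln(1/x)\ge1-x$. Hence $\sum_iq_{X_i}(S_i)\le n\ln(2n)$ in every run. By (2) and (6),
$$\mathbb E|T^*|\le\beta n\ln(2n)=O(n\log^3n/L).$$
For a large enough $c$, Markov's inequality gives $|T^*|\le\tau$ with probability at least $1/2$.

For a fixed seed, the edge sets of size at most $\tau$ produce at most $(m+1)^\tau$ outputs. Each $L$-optimal matching is among these outputs with probability at least $1/2$. Taking expectations shows that there are at most $2(m+1)^\tau$ such matchings. ∎

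## 5. Proof of Theorem B and the corollary

The graph has at most $n!$ perfect matchings, so we may assume that $d\le n$ and that $n$ is large. Put
$$L=\Big\lceil\sqrt{n\log^3n/d}\,\Big\rceil\le n .$$
Let $\Pi$ be the linear map. Number the edges $e_1,\dots,e_m$, and define the generic weight vector $u_{e_i}=2^i$. For $\lambda\in\mathbb R^d$, put
$$w_\lambda=u+\Pi^{\mathsf T}\lambda .$$

Let $v$ be a vertex of the image polytope. Choose a linear functional $\mu_v$ whose minimum on that polytope is attained only at $v$. Put $\lambda_v=t\mu_v$ with $t$ large. The alternating sum of $w_{t\mu_v}$ around any cycle is an affine function of $t$ that is nonzero at $t=0$. So $w_{\lambda_v}$ is generic for all large $t$. Also, for all large $t$, its minimum-weight perfect matching $M_v$ satisfies $\Pi M_v=v$. In particular, the matchings $M_v$ are distinct.

The graph has at most $n^{2L}$ cycles of size at most $L$. Fix a sign convention for the alternating sum around each of them. These sums are affine functions of $\lambda$, and none vanishes at any $\lambda_v$. Group the vertices $v$ according to the signs of these functions at $\lambda_v$. An arrangement of $H$ hyperplanes in $\mathbb R^d$ has at most $(H+1)^d$ regions, so there are at most $(n^{2L}+1)^d$ groups.

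Whether a given matching is $L$-optimal depends only on these signs. If $v$ and $v'$ are in the same group, then $M_{v'}$ is therefore $L$-optimal for $w_{\lambda_v}$. By Theorem C, each group has at most $2(n^2+1)^\tau$ members. The number of vertices is at most
$$(n^{2L}+1)^d\cdot2(n^2+1)^\tau=n^{O(dL+n\log^3n/L)}=2^{O(\sqrt{dn}\log^{5/2}n)}.\qquad∎$$

*Proof of the corollary.* Each finite entry of the matrix polynomial, evaluated at $y\in\mathbb R$, is a minimum of at most $t$ affine functions of $y$. The breakpoints of the entries divide $\mathbb R$ into at most $n^2t$ intervals.

On one such interval, the finite entries have the form $a_e+b_ey$. The characteristic polynomial function there is $\min_M\big(a(M)+b(M)y\big)$. Each of its affine pieces corresponds to a different vertex of the image of the perfect matching polytope under $p\mapsto(a\cdot p,b\cdot p)$. Apply Theorem B with $d=2$ and sum over the intervals. ∎

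## 6. Proof of Theorem A

Among parallel edges with the same label, keep only a cheapest one. Then $m\le(D+1)n^2\le2n^3$.

Scale the weights to integers, and replace the weight $w_i$ of the $i$th edge by $2^mw_i+2^{i-1}$. This preserves strict inequalities between the weights of edge sets, and it gives distinct edge sets distinct weights. So we may assume that $w$ is integral and generic, and that every attainable label sum has a unique optimal matching.

The plan is to show that such a matching is $L$-optimal for some weight vector $w-\lambda r$, once a few of its edges are removed. We use a classical zero-sum fact, due to Lambert [14].

**Lemma 5.** *A family consisting of $\Delta$ integers in $[1,\Delta]$ and $\Delta$ integers in $[-\Delta,-1]$ has a nonempty subfamily with sum zero.*

*Proof.* Start with sum 0. Add an unused positive term when the current sum is at most 0, and an unused negative term otherwise. Stop when no term of the required sign remains.

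All partial sums lie in $[-\Delta+1,\Delta]$. When we stop, one of the two signs has been required $\Delta+1$ times. So $\Delta+1$ partial sums lie in $[-\Delta+1,0]$, or $\Delta+1$ of them lie in $[1,\Delta]$. Two of these are equal, and the terms between them have sum zero. ∎

Let $\mathcal R$ consist of 0 and all ratios
$$\frac{\text{alternating sum of }w\text{ around }C}{\text{alternating sum of }r\text{ around }C},$$
where $C$ is a cycle of $G$ of size at most $L$ and the denominator is nonzero. Put
$$\zeta=\frac1{2(Dn)^2},\qquad\mathcal S=\{\rho\pm\zeta:\rho\in\mathcal R\}.$$
The set $\mathcal S$ can be listed in time $(m+1)^{O(L)}$ times a polynomial in the input length.

The corresponding ratio for a cycle of any size is a fraction with denominator at most $Dn$. Two distinct such fractions differ by at least $2\zeta$. Hence no element of $\mathcal S$ is such a fraction, and $w-\lambda r$ is generic for every $\lambda\in\mathcal S$.

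**Lemma 6.** *Let $M$ be the minimum-weight perfect matching with label sum $k$. There are $\lambda\in\mathcal S$ and $T_0\subseteq M$ with $|T_0|\le2DL^2$ such that $M\setminus T_0$ is $L$-optimal for $w-\lambda r$ in $G-V(T_0)$.*

*Proof.* Put $\Delta=DL$. In this proof, "cycle" means an $M$-alternating cycle of size at most $L$. Every cycle has $|r\langle C\rangle|\le\Delta$. Call it *rising* if $r\langle C\rangle>0$ and *falling* if $r\langle C\rangle<0$. In both cases its *slope* is $w\langle C\rangle/r\langle C\rangle$.

Select pairwise vertex-disjoint cycles greedily, in two rounds.

1. Repeatedly select an available rising cycle of least slope, until $\Delta$ have been selected or none is available.
2. Repeatedly select an available falling cycle of greatest slope, until $\Delta$ have been selected or none is available.

Let $T_0$ consist of the edges of $M$ on the selected cycles. Then $|T_0|\le2\Delta L$.

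In $G-V(T_0)$, let $a$ be the least slope of a rising cycle, or $+\infty$ if there is none. Let $b$ be the greatest slope of a falling cycle, or $-\infty$ if there is none. We claim that $b<a$.

This needs proof only when both are finite. In that case each round selected $\Delta$ cycles. By the greedy rule, the selected rising cycles satisfy $w\langle C\rangle\le a\,r\langle C\rangle$, and the selected falling cycles satisfy $w\langle C\rangle\le b\,r\langle C\rangle$.

By Lemma 5, some nonempty subfamily of the selected cycles has total label change zero. Let $s>0$ be the total label change of its rising members. Switching $M$ along this subfamily gives a different perfect matching with label sum $k$. Its weight exceeds $w(M)$ by at most $(a-b)s$. Since $M$ is the unique optimum, $a>b$.

If $a$ is finite, take $\lambda=a-\zeta$. If only $b$ is finite, take $\lambda=b+\zeta$. If neither is finite, take $\lambda=\zeta$. In every case $\lambda\in\mathcal S$ and $b<\lambda<a$. Thus $(w-\lambda r)\langle C\rangle>0$ for every rising or falling cycle of $G-V(T_0)$. The same inequality holds when $r\langle C\rangle=0$, by the optimality of $M$. ∎

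**The algorithm.** For bounded $n$, use exhaustive search. Otherwise put
$$L=\big\lceil(n/D)^{1/3}\log n\big\rceil\le n .$$
Choose a random seed $\xi$. Enumerate all triples $(\lambda,T_0,T)$ in which $\lambda\in\mathcal S$, $T_0$ is a matching with at most $2DL^2$ edges, and $T$ is a set of at most $\tau$ edges of $G-V(T_0)$. For each triple, compute
$$T_0\ \cup\ \mathrm{Dec}\big(G-V(T_0),\,w-\lambda r,\,n,\,L,\,T;\,\xi\big).$$
Discard failures and results that are not perfect matchings. For each label sum, keep the cheapest matching found.

By Lemma 6 and Theorem C, the optimum for any given attainable $k$ is found with probability at least $1/2$. There are at most $Dn+1$ values of $k$. After $\lceil\log(3(Dn+1))\rceil$ independent repetitions, all optima have been found with probability at least $2/3$. No matching is ever reported for an unattainable $k$.

Each triple takes polynomial time. The number of triples is
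$$(m+1)^{O(DL^2+n\log^3n/L)}=2^{O(D^{1/3}n^{2/3}\log^3n)}.\qquad∎$$

## 7. What remains open

These results give subexponential bounds for both problems, but they settle neither completely. It remains open whether the tropical characteristic polynomial can be computed in polynomial time, and the algorithm above is randomized. The maximum size of a shadow of the Birkhoff polytope now lies between $2^{\Omega(\log^2n)}$ and $2^{\tilde O(\sqrt n)}$. Since Theorem C is tight up to logarithmic factors in the exponent, better powers of $n$ will need more than a better count of $L$-optimal matchings.

## References

1. M. Akian, R. Bapat, S. Gaubert, *Non-archimedean valuations of eigenvalues of matrix polynomials*, Linear Algebra Appl. 498 (2016); arXiv:1601.00438.
2. M. Akian, S. Gaubert, D. Kiani, H. Tavakolipour, *Spectral properties of positive definite matrices over symmetrized tropical algebras and valued ordered fields*, arXiv:2412.10602.
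3. J. Bourgain, *On Lipschitz embedding of finite metric spaces in Hilbert space*, Israel J. Math. 52 (1985).
4. R. E. Burkard, P. Butkovič, *Finding all essential terms of a characteristic maxpolynomial*, Discrete Appl. Math. 130 (2003).
5. P. Butkovič, S. Lewis, *On the job rotation problem*, Discrete Optim. 4 (2007).
6. P. J. Carstensen, *The complexity of some problems in parametric linear and combinatorial programming*, PhD thesis, University of Michigan, 1983.
7. Y. Du, *Bipartite exact matching in P*, arXiv:2604.01571.
8. E. Gassner, B. Klinz, *A fast parametric assignment algorithm with applications in max-algebra*, Networks 55 (2010).
9. D. Goel, *Deterministic exact matching in subexponential time*, arXiv:2612.04427.
10. P. Hrubeš, A. Yehudayoff, *Shadows of Newton polytopes*, CCC 2021; Israel J. Math. 256 (2023), 311–343.
11. P. Koiran, N. Portier, S. Tavenas, S. Thomassé, *A τ-conjecture for Newton polygons*, Found. Comput. Math. 15 (2015).
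12. T. Leighton, S. Rao, *Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms*, J. ACM 46 (1999).
13. N. Linial, E. London, Y. Rabinovich, *The geometry of graphs and some of its algorithmic applications*, Combinatorica 15 (1995).
14. J.-L. Lambert, *Une borne pour les générateurs des solutions entières positives d'une équation diophantienne linéaire*, C. R. Acad. Sci. Paris Sér. I 305 (1987).
15. K. Mulmuley, U. V. Vazirani, V. V. Vazirani, *Matching is as easy as matrix inversion*, Combinatorica 7 (1987), 105–113.
16. C. H. Papadimitriou, M. Yannakakis, *The complexity of restricted spanning tree problems*, J. ACM 29 (1982).
17. R. Paturi, P. Pudlák, F. Zane, *Satisfiability coding lemma*, FOCS 1997.
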